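\documentclass[10pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_2}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nm}{Nm}
\numberwithin{equation}{section}

\title{Polynomials over $\FF_{2^r}$ with prescribed M\"obius sign\\ and $n-O(\sqrt{n})$ prescribed coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that there is a squarefree monic polynomial of degree $n$ over $\FF_{2^r}$ in which all but the last $O(\sqrt n)$ coefficients are prescribed, as well as the parity of the number of irreducible factors. In other words, the M\"obius function changes sign in every interval of length $\exp(O(\sqrt{\log X}))$ around a polynomial of norm $X$. The Riemann Hypothesis gives length $X^{1/2+o(1)}$. More generally, every sign pattern occurs in every progression of this length, so that Linnik's problem for the sign of the M\"obius function has the optimal exponent $1$. We also obtain all sign patterns on the values of separable polynomials of any degree. The proofs combine a $2$-adic formula for the M\"obius function with the polynomial method.
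\end{abstract}

\section{Introduction}
Let $q=p^r$ be a prime power, and write $A=\FF_q[T]$ and $K=\FF_q(T)$. We write $\mathcal{M}_{n,q}$ for the monic polynomials of degree $n$ in $A$, and $A_h$ for the space of polynomials of degree less than $h$. A prime is a monic irreducible polynomial, and $|f|=q^{\deg f}$. The M\"obius function $\mu(f)$ is $(-1)^j$ if $f$ is a non-zero constant times a product of $j$ distinct primes, and is $0$ otherwise.

Given $t_1,\ldots,t_\ell\in\FF_q$, an old problem asks how the polynomials in
\begin{equation}\label{eq:interval}
T^n+t_1T^{n-1}+\cdots+t_\ell T^{n-\ell}+A_h,\qquad h=n-\ell,
\end{equation}
factor. This set plays the role of an interval of length $q^h$ around an integer of size $X=q^n$. For very small $\ell$ there are exact results, starting with Carlitz \cite{Car52}. For $\ell=3$ and $q=2^r$, Gorodetsky \cite{Gor19} proved that the normalized count of primes is periodic in $n$, and he showed that periodicity fails once $\ell\ge4$. For $\ell\le(\frac12-\delta)n$ there are asymptotic results, which come from the characters of Hayes \cite{Hay65} and Weil's Riemann Hypothesis; see \cite{Gor20}.

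This paper is about the range $\ell>n/2$ with $q$ fixed. There the Riemann Hypothesis does not even decide whether $\mu$ takes both signs on \eqref{eq:interval}. This is the parity problem in its simplest form, and an interval on which $\mu$ omits the value $-1$ contains no prime.

The same barrier is familiar over $\ZZ$. Matom\"aki and Radziwi\l\l{} \cite{MR16} proved that the Liouville function changes sign in $[X,X+C\sqrt X]$. Matom\"aki and Ter\"av\"ainen \cite{MT26}, improving on Ford and Radziwi\l\l{} \cite{FR26}, found both signs below $M^{2+o(1)}$ in every reduced class modulo $M$. For values of polynomials, sign changes were conjectured by Cassaigne \emph{et al.} \cite{CFMRS00}.

Over $\FF_q[T]$, geometric methods go further when $q$ is large. For the limit $q\to\infty$ see Keating and Rudnick \cite{KR16}, Carmon \cite{Car15} and Sawin \cite{Saw21}. Sawin and Shusterman \cite[Thm.~1.7]{SS22a} obtained cancellation of $\mu$ in progressions and intervals of length $X^\theta$, provided $p$ is odd and $q>p^2e^2(2/\theta-1)^2$. Sawin \cite{Saw24} treated squarefree moduli for $q$ large in terms of $\theta$ alone. For small fields, Sawin and Shusterman \cite[Thm.~1.11]{SS22a} proved that in characteristic $3$ the M\"obius function changes sign in all intervals of length $X^{3/7+\delta}$, and they asked what can be done in characteristic $2$. For a fixed $q$, each of these results needs the length to exceed a fixed power of $X$.

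\subsection{Results}
From now on $q=2^r$. Our first theorem reaches intervals that are shorter than every power of $X$.

\begin{thm}\label{thm:coeff}
There is an absolute constant $C$ with the following property. Let $q=2^r$, let $n\ge1$ and let
\[
0\le\ell\le n-C\sqrt n.
\]
For any $t_1,\ldots,t_\ell\in\FF_q$ and any $\varepsilon\in\{\pm1\}$, the set \eqref{eq:interval} contains a polynomial $f$ with $\mu(f)=\varepsilon$.
\end{thm}

We prove a quantitative version for sign patterns in arbitrary progressions. Call $F_1,\ldots,F_k\in A[x]$ \emph{admissible} if for every prime $P$ there is $g\in A$ such that $P^2$ divides none of the $F_i(g)$. This is necessary for the $F_i$ to take squarefree values simultaneously. Put
\[
\Delta(n,h)=\min\Big(\sqrt n,\ \frac nh\log n\Big).
\]

\begin{thm}\label{thm:patterns}
For every $k\ge1$ there is a constant $C$, depending only on $k$, with the following property. Let $q=2^r$, let $M\in A$ be monic, and let $n\ge1$ and $h$ satisfy
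\[
C\sqrt n\le h\le n-\deg M.
\]
Let $f_1,\ldots,f_k\in\mathcal{M}_{n,q}$ be distinct and coprime to $M$, and assume that the polynomials $f_i+Mx$ are admissible. Then for any $\varepsilon_1,\ldots,\varepsilon_k\in\{\pm1\}$,
\[
\#\{g\in A_h:\ \mu(f_i+Mg)=\varepsilon_i\text{ for all }i\}\ge q^{h-C\Delta(n,h)}.
\]
\end{thm}

For fixed $q$ and length $X^\theta$, each pattern therefore has density at least $(\log X)^{-O(1/\theta)}$. The case $k=1$ answers the analogue of the question of \cite{FR26,MT26} with the best possible exponent: both signs appear below $|M|^{1+o(1)}$.

\begin{cor}\label{cor:linnik}
There is an absolute constant $C$ with the following property. Let $q=2^r$, let $M\in A$ be non-constant, let $a$ be coprime to $M$ and let $\varepsilon\in\{\pm1\}$. For every $n\ge\deg M+C\sqrt{\deg M}$ there is $f\in\mathcal{M}_{n,q}$ with $f\equiv a\bmod M$ and $\mu(f)=\varepsilon$.
\end{cor}

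The method also applies to polynomials of any degree.

\begin{thm}\label{thm:values}
Let $q=2^r$. Let $F_1,\ldots,F_k\in A[x]$ be admissible, irreducible, pairwise non-associate, and separable of positive degree in $x$. There is a constant $C$, depending only on $q$ and the $F_i$, with the following property. If $n\ge1$, $C\sqrt n\le h\le n$ and $f\in\mathcal{M}_{n,q}$, then for any $\varepsilon_1,\ldots,\varepsilon_k\in\{\pm1\}$,
\[
\#\{g\in A_h:\ \mu(F_i(f+g))=\varepsilon_i\text{ for all }i\}\ge q^{h-C\Delta(n,h)}.
\]
\end{thm}

Separability cannot be dropped, by the examples of Swan \cite{Swa62} and of Conrad, Conrad and Gross \cite{CCG08}. Sawin and Shusterman \cite{SS22b} proved cancellation of $\mu$ along a separable polynomial when $q$ is odd and large in terms of $p$ and the degree. In Theorem \ref{thm:values} a single field, such as $\FF_2$, serves for all degrees.

These theorems give lower bounds only. We do not prove that $\mu$ has mean zero in such intervals, or that they contain primes, and the argument is specific to characteristic $2$. We do not know the true threshold for $h$. The Chinese Remainder Theorem produces intervals with $h\sim\log_qn$ on which $\mu$ vanishes.

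\subsection{Methods and interpretation}
We use neither $L$-functions nor bounds for character sums. As in \cite{Swa62,CCG08,SS22a}, we restrict $\mu$ to a family of polynomials with essentially the same derivative. In odd characteristic this turns $\mu$ into a shifted quadratic character. In characteristic $2$ we find in \S\ref{sec:formula} that it turns $\mu$ into a sum of inverses. Roughly,
\begin{equation}\label{eq:sketch}
\mu(f+Ms^8)=\pm(-1)^{\phi(s)},\qquad \phi(s)=\sum_{P\mid B}\Tr_P\Big(\frac{c_P}{s+a_P}\Big),\qquad B^2=(fM)'.
\end{equation}
The modulus $B$ has degree of order $n$, while $s$ only has degree $O(\sqrt n)$.

The main new ingredient is Proposition \ref{prop:poly}, which shows that $\phi$ is non-constant even on such a small range. View $\phi$ as a polynomial in the binary coordinates of $s$. With $x=s+a_P$, each term of the trace is a multiple of some $x^{-2^i}$. The functions $x^{2^j}$ have degree $1$, and
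\[
x^{2^j}\cdot x^{-2^i}=x^{2^i}x^{2^{i+1}}\cdots x^{2^{j-1}}
\]
has degree at most $j-i$. So multiplying $\phi$ by about $\sqrt n$ evenly spaced functions of degree $1$ gives a function of degree $O(\sqrt n)$. For a single trace this is the upper bound of Nawaz, Gong and Gupta \cite{NGG06} on the algebraic immunity of the inverse function, which is sharp by Feng and Gong \cite{FG13}.

To see that the resulting function is not zero, we arrange for $B$ to have a prime factor whose degree is somewhat larger than the spacing. That prime contributes a term of higher degree than all the others, and a Vandermonde determinant shows that this term survives on short polynomials. The use of leading terms on subspaces is in the spirit of Ben-Sasson and Kopparty \cite{BK12}. The density bounds come from varying the multiplier and counting dimensions, in the spirit of Smolensky \cite{Smo87}. Theorems \ref{thm:coeff} and \ref{thm:patterns} are proved in \S\ref{sec:prog}, and Theorem \ref{thm:values} in \S\ref{sec:values}.

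We use the following notation throughout. For each prime $P$ we fix a root $\beta_P\in\Fbar$, identify $A/P$ with $\FF_q(\beta_P)$, and write $\Tr_P$ for the trace from this field to $\FF_2$. Inside a trace we set $c/0=0$. We write $v_P$ for the valuation at $P$. Every derivative in $A$ is a square, and we put
\[
\partial f=\sqrt{f'},\qquad\text{so that}\qquad \partial(u^2+Tv^2)=v.
\]
The map $\partial$ is additive, satisfies $\partial(u^2f)=u\,\partial f$, and vanishes exactly on squares. It extends with the same properties to finite separable extensions of $K$, where it commutes with automorphisms over $K$. We have
\begin{equation}\label{eq:partial}
\Big(\frac fM\Big)'=\frac{\partial(fM)^2}{M^2},\qquad \partial\big((f+Mg)M\big)=\partial(fM)+M\,\partial g.
\end{equation}
If $V$ is a finite-dimensional vector space over $\FF_2$, a function $V\to\Fbar$ is a unique multilinear polynomial in the coordinates. Its degree does not depend on the basis, and we call it the \emph{degree} of the function.

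\section{The M\"obius function along eighth powers}\label{sec:formula}
\subsection{Auxiliary lemmas}
Let $\OO$ be the ring of integers of the unramified extension of $\QQ_2$ with residue field $\FF_q$. A bar denotes reduction modulo $2$. A \emph{lift} of $f\in A$ is a polynomial $\wt f\in\OO[T]$ of the same degree that reduces to $f$, and is monic if $f$ is.

\begin{lem}[Swan]\label{lem:swan}
There is a character $\eta\colon\OO^\times\to\{\pm1\}$ such that $\eta(1+4c)=(-1)^{\Tr_{\FF_q/\FF_2}\bar c}$ for all $c\in\OO$. For squarefree $f\in\mathcal{M}_{n,q}$ and any lift $\wt f$,
\[
\mu(f)=(-1)^n\eta(\disc\wt f).
\]
\end{lem}

\begin{proof}
By Hensel's lemma, $1+4c$ is a square exactly when $\bar c$ has trace $0$. Since $\OO^\times$ modulo squares is an $\FF_2$-vector space, $\eta$ exists. The polynomial $\wt f$ splits in an unramified extension. So its discriminant is either a square, or a square times $1+4c$ with $\bar c$ of trace $1$. By Swan's theorem \cite{Swa62}, it is a square if and only if the number of prime factors of $f$ has the parity of $n$.
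\end{proof}

Note that $\eta$ depends only on its argument modulo $8$.

For a prime $P$, let $\OO_P$ be the unramified extension of $\OO$ with residue field $A/P$. Fix $\wt\beta_P\in\OO_P$ reducing to $\beta_P$ and put $\tau=T-\wt\beta_P$. Suppose that $\Phi\in\OO_P[[\tau]]$ and that $\bar\Phi'$ vanishes to order exactly $2$ at $\tau=0$. By the Weierstrass preparation theorem, $\Phi'$ has exactly two zeros $\tau_1,\tau_2$ in the open unit disc, counted with multiplicity. For $\wt s\in\OO[T]$ define
\[
\mathcal{N}_P(\wt s)=\Nm_{\OO_P/\OO}\prod_{j=1}^2\big(\Phi+\wt s^{\,8}\big)\big|_{\tau=\tau_j}.
\]

\begin{lem}\label{lem:local}
There are $a_P,c_P\in A/P$ such that the following holds for every $\wt s\in\OO[T]$, with reduction $s$. The element $\mathcal{N}_P(\wt s)$ is a unit if and only if $s\not\equiv a_P\bmod P$, and in that case
\[
\eta(\mathcal{N}_P(\wt s))=(-1)^{\Tr_P(c_P/(s+a_P))}.
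\]
If $\bar\Phi\equiv P^2+P^3\bmod\tau^4$, then $a_P=0$ and $c_P=1$.
\end{lem}

\begin{proof}
Write $\bar\Phi=\sum\phi_j\tau^j$, so that $\phi_1=0$ and $\phi_3\ne0$. Write $\Phi'$ as a unit times $W=\tau^2+2b\tau+2c$, and let $R=\OO_P[[\tau]]/(W)$. This ring is free of rank $2$ over $\OO_P$. Since $\phi_1=0$, division by $W$ gives
\[
\Phi=\Phi_0+2\nu\tau+W\Psi,\qquad \Phi_0,\nu\in\OO_P,\qquad \bar\Psi=\phi_2+\phi_3\tau+\cdots.
\]
Differentiating, we get $2\nu+2(\tau+b)\Psi=0$ in $R$. We divide by $2$ and reduce, to find
\[
\bar\nu+(\tau+\bar b)(\phi_2+\phi_3\tau)\equiv0\bmod\tau^2.
\]
Hence $\bar b=\phi_2/\phi_3$ and $\bar\nu=\bar b\phi_2$, so that $\bar b\bar\nu=\phi_2^3/\phi_3^2$.

Write $\wt s=s_0+s_1\tau$ in $R$. Then $\bar s_0=s(\beta_P)$. As $\tau^2\in2R$, we have $\wt s^{\,2}\equiv s_0^2\bmod2R$, and so $\wt s^{\,8}\equiv s_0^8\bmod8R$. With $\zeta=\Phi_0+s_0^8$, the product over $j$ is
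\[
\Nm_{R/\OO_P}(\Phi+\wt s^{\,8})\equiv\Nm_{R/\OO_P}(\zeta+2\nu\tau)\equiv\zeta^2-4b\nu\zeta\pmod8.
\]
Define $a_P$ and $c_P$ by $a_P^8=\phi_0$ and $c_P^8=\phi_2^3/\phi_3^2$. Then $\bar\zeta=(s(\beta_P)+a_P)^8$, which gives the first claim. If $\zeta$ is a unit, then modulo $8$ the element $\mathcal{N}_P(\wt s)$ is a square times $1-4\Tr_{\OO_P/\OO}(b\nu/\zeta)$. The formula follows, because $\Tr_P$ is invariant under squaring.

For the last claim, we have $\phi_0=0$, $\phi_2=P'(\beta_P)^2$ and $\phi_3=P'(\beta_P)^3$.
\end{proof}

The next lemma deals with the primes that divide the modulus of a progression.

\begin{lem}\label{lem:nilpotent}
Let $R$ be a commutative $\OO$-algebra that is free of finite rank. Let $\xi\in R[x_1,\ldots,x_e]$ have degree at most $8$, and suppose that $\xi(x)^4\in2R$ for all $x\in\{0,1\}^e$. Then $\Nm_{R/\OO}(1+\xi(x))$ is a unit for these $x$, and
\[
\eta\big(\Nm_{R/\OO}(1+\xi(x))\big)=(-1)^{\kappa(x)}
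\]
for a function $\kappa\colon\FF_2^e\to\FF_2$ of degree at most $128$.
\end{lem}

\begin{proof}
The eigenvalues of multiplication by $\xi(x)$ have $2$-adic valuation at least $1/4$. Their $j$-th elementary symmetric function lies in $\OO$, so it is divisible by $2$ for $j\ge1$ and by $8$ for $j\ge9$. It is a polynomial of degree at most $8j$ in $x$. Hence on $\{0,1\}^e$,
\[
\Nm_{R/\OO}(1+\xi(x))\equiv1+2\sum_{|I|\le64}\lambda_Ix^I\pmod8,\qquad x^I=\prod_{i\in I}x_i.
\]
Here $\lambda_I\in\OO$, because each coefficient of a multilinear polynomial is an alternating sum of its values. Order the sets $I$ in any way. Modulo $8$, the right side equals
\[
\prod_I(1+2\lambda_Ix^I)\cdot\Big(1+4\sum_{I<J}\lambda_I\lambda_Jx^Ix^J\Big).
\]
If $\eta(1+2\lambda_I)=(-1)^{\kappa_I}$, we may therefore take
\[
\kappa=\sum_I\kappa_Ix^I+\sum_{I<J}\Tr_{\FF_q/\FF_2}(\bar\lambda_I\bar\lambda_J)\,x^Ix^J.\qedhere
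\]
\end{proof}

\subsection{Formula for \texorpdfstring{$\mu$}{mu}}
We can now make \eqref{eq:sketch} precise.

\begin{proposition}\label{prop:formula}
Let $f\in\mathcal{M}_{n,q}$ and let $M,Q$ be monic, with $(f,M)=1$ and $n+\deg M$ odd. Suppose that $\partial(fM)=B_1B_2$ with $B_1,B_2$ monic, where
\begin{enumerate}
\item $B_1$ divides $(MQ)^2$ and is coprime to $f$,
\item $B_2$ is squarefree and coprime to $MQ$.
\end{enumerate}
Let $V\subseteq QA$ be an $\FF_2$-subspace such that $\deg(Ms^8)<n$ for all $s\in V$. Then there are $a_P,c_P\in A/P$ for $P\mid B_2$, and $\kappa\colon V\to\FF_2$ of degree at most $128$, with the following property. If $s\in V$ and $s\not\equiv a_P\bmod P$ for all $P\mid B_2$, then
\[
\mu(f+Ms^8)=(-1)^{\phi(s)},\qquad\phi(s)=\kappa(s)+\sum_{P\mid B_2}\Tr_P\Big(\frac{c_P}{s+a_P}\Big).
\]
If $P\mid B_2$ and $f/M\equiv P^2+P^3\bmod P^4$, then $a_P=0$ and $c_P=1$.
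\end{proposition}

\begin{proof}
Choose lifts $\wt f$ and $\wt M$, and lifts $\wt s_j$ of a basis $s_j$ of $V$. For $s=\sum x_js_j$ with $x_j\in\{0,1\}$, put $\wt s=\sum x_j\wt s_j$. Then $\wt f_s=\wt f+\wt M\wt s^{\,8}$ is a lift of $f+Ms^8$, and
\begin{equation}\label{eq:wronskian}
\wt f_s'\wt M-\wt f_s\wt M'\equiv\wt f'\wt M-\wt f\wt M'\pmod8.
\end{equation}
The right side has leading coefficient $n-\deg M$, which is a unit. Let $W$ be its monic associate. Then $\bar W=B_1^2B_2^2$.

For monic $H\in\OO[T]$, write $\Nm_H$ for the norm from $\OO[T]/(H)$ to $\OO$. If $H_1,H_2$ are monic, then $\Nm_{H_1}(H_2)=(-1)^{\deg H_1\deg H_2}\Nm_{H_2}(H_1)$. In particular, $\Nm_{\wt f_s}(\wt M)=\pm\Nm_{\wt M}(\wt f)$ is a unit that does not depend on $s$. Applying $\Nm_{\wt f_s}$ to \eqref{eq:wronskian} gives
\begin{equation}\label{eq:disc}
\disc\wt f_s\equiv u\,\Nm_W(\wt f_s)\pmod8,
\end{equation}
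where $u$ is a unit independent of $s$. By Hensel's lemma $W=W_1\prod_{P\mid B_2}W_P$, where $W_1$ and $W_P$ are lifts of $B_1^2$ and $P^2$. The norm in \eqref{eq:disc} factors accordingly.

In $R=\OO[T]/(W_1)$ the element $\wt f$ is a unit. The element $\xi=\wt M\wt s^{\,8}/\wt f$ satisfies $\xi^4\in2R$, since $B_1^2$ divides $(Ms^8)^4$. So Lemma \ref{lem:nilpotent} applies to
\[
\Nm_{W_1}(\wt f_s)=\Nm_{W_1}(\wt f)\,\Nm_{W_1}(1+\xi).
\]
For $P\mid B_2$, take $\Phi=\wt f/\wt M\in\OO_P[[\tau]]$. By \eqref{eq:partial}, $\bar\Phi'$ vanishes to order exactly $2$. The roots of $W_P$ are $\wt\beta_P+\tau_1$, $\wt\beta_P+\tau_2$ and the conjugate pairs over the other roots of $P$. So Lemma \ref{lem:local} applies to
\[
\Nm_{W_P}(\wt f_s)=\Nm_{W_P}(\wt M)\,\mathcal{N}_P(\wt s).
\]
If $s\not\equiv a_P\bmod P$ for all $P\mid B_2$, then all these factors are units, and $f+Ms^8$ is squarefree. We now apply Lemma \ref{lem:swan}, and absorb the signs that do not depend on $s$ into $\kappa$.
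\end{proof}

\section{Sums of inverses on short polynomials}\label{sec:poly}
\subsection{Auxiliary lemmas}
In this section the degree of a function is the one defined at the end of the introduction. The degree of a product is at most the sum of the degrees.

\begin{lem}\label{lem:degree}
Let $V$ be a finite-dimensional vector space over $\FF_2$.
\begin{enumerate}
\item If $x\colon V\to\Fbar$ has degree at most $1$ and $e\ge1$, then the degree of $x^e$ is at most the number of ones in the binary expansion of $e$.
\item If $V=U\oplus V'$ and $\Pi$ has degree less than $e+\dim U$, then the function $v\mapsto\sum_{u\in U}\Pi(u+v)$ on $V'$ has degree less than $e$.
\item Fix a basis of $\Hom(V,\Fbar)$ over $\Fbar$. The products of $e$ distinct basis elements are linearly independent modulo functions of degree less than $e$.
\end{enumerate}
\end{lem}

\begin{proof}
The first part holds because each $x^{2^j}$ has degree at most $1$. The second holds because a monomial sums to zero over $U$ unless it contains every coordinate of $U$. For the third, consider the functions of degree at most $e$ modulo those of smaller degree. This space has dimension $\binom{\dim V}{e}$ and is spanned by products of $e$ basis elements. By the first part, products with a repeated factor vanish in it. The remaining $\binom{\dim V}{e}$ products must form a basis.
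\end{proof}

The following lemma is a variant of the argument of \cite{NGG06}.

\begin{lem}\label{lem:denominator}
Let $x\colon V\to\FF_{q^e}$ have degree at most $1$, and let $c\in\FF_{q^e}$. Let $J\subseteq\ZZ/e\ZZ$ be a set such that among any $b$ consecutive integers, one has its residue in $J$. Then
\[
\Tr_{\FF_{q^e}/\FF_2}(c/x)\prod_{j\in J}x^{q^j}
\]
has degree at most $|J|+rb$.
\end{lem}

\begin{proof}
The trace is a linear combination of the functions $x^{-2^i}$ with $0\le i<re$. Given $i$, choose an integer $j$ with residue in $J$ and $i<rj\le i+rb$. Then $x^{q^j}x^{-2^i}=x^{2^{rj}-2^i}$, also at the zeros of $x$. The exponent has $rj-i\le rb$ ones in its binary expansion, so Lemma \ref{lem:degree}(1) finishes the proof.
\end{proof}

\subsection{Prescribing the values}
Let $k,N,m,w$ be positive integers with $m\ge k$, and put
\begin{equation}\label{eq:params}
y=mw,\qquad\sigma=\lceil N/m\rceil,\qquad\rho=\max\big(2^{-\sigma},\,1-N2^{-w}\big).
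\end{equation}

\begin{proposition}\label{prop:poly}
Assume that $y\ge64$. Let $Q$ be monic, and let $P_1,\ldots,P_k$ be distinct primes of degree $d\ge2y+2$ that do not divide $Q$. For $1\le i\le k$, let $\mathcal{P}_i$ be a set of primes of degree greater than $y$ that do not divide $QP_1\cdots P_k$. Assume that
\[
\sum_{i=1}^k\sum_{P\in\mathcal{P}_i}\deg P\le N.
\]
On $V=QA_{kd+\sigma}$ consider functions
\[
\phi_i(s)=\Tr_{P_i}\Big(\frac1s\Big)+\kappa_i(s)+\sum_{P\in\mathcal{P}_i}\Tr_P\Big(\frac{c_{i,P}}{s+a_{i,P}}\Big),
\]
where $a_{i,P},c_{i,P}\in A/P$ and $\kappa_i\colon V\to\FF_2$ has degree at most $128$. Let $\delta_1,\ldots,\delta_k\in\FF_2$. Then there are at least $\rho q^\sigma$ elements $s\in V$ at which no denominator vanishes and $\phi_i(s)=\delta_i$ for all $i$.
\end{proposition}

\begin{proof}
Let $\mathcal{E}$ be the set of such $s$. Write $V=U\oplus V'$, where
\[
U=QA_{kd},\qquad V'=QP_1\cdots P_kA_\sigma.
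\]
Reduction maps $U$ isomorphically onto $\prod_iA/P_i$, and maps $V'$ to zero. We construct many functions supported on $\mathcal{E}$, and show that their sums over $U$ are linearly independent.

We first choose the multipliers. For $P\in\mathcal{P}_i$ of degree $e$, put $x_{i,P}(s)=s(\beta_P)+a_{i,P}$. The \emph{marks} of the pair $(i,P)$ are the functions
\[
x_{i,P}^{q^j},\qquad j=i,\ i+m,\ \ldots,\ i+(\lfloor e/m\rfloor-1)m,
\]
ordered cyclically by $j\in\ZZ/e\ZZ$. Each pair has at least $w$ marks, and there are at most $N/m\le\sigma$ marks in total.

The linear part of a mark is evaluation at $\beta_P^{q^j}$. These points are distinct for distinct marks, because $1\le j\le e$, $j\equiv i\bmod m$ and $m\ge k$. None of them is a root of $QP_1\cdots P_k$. By the Vandermonde determinant, the linear parts of the marks are linearly independent on $V'$. We extend the marks to a set $\mathcal{L}$ of $r\sigma$ functions of degree $1$ on $V$, whose linear parts restrict to a basis of $\Hom(V',\Fbar)$.

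Call a subset $S\subseteq\mathcal{L}$ \emph{dense} if it contains at least one of any $w$ cyclically consecutive marks of each pair. A uniformly random subset contains all the marks with probability at least $2^{-\sigma}$. By the union bound, it fails to be dense with probability at most $N2^{-w}$. So there are at least $\rho2^{r\sigma}=\rho q^\sigma$ dense subsets.

Let $S$ be dense, and put $x_i(s)=s(\beta_{P_i})$. Define
\[
\Pi_S=\prod_{\lambda\in S}\lambda\cdot\prod_{i=1}^kx_i\,(\phi_i+\delta_i+1).
\]
Since $S$ contains a mark of every pair, $\Pi_S$ vanishes outside $\mathcal{E}$.

Next we find the top-degree part of $\Pi_S$. Let $S_i$ be the set of marks in $S$ that belong to the index $i$, and let $\Lambda_i$ be their product. Write $\phi_i+\delta_i+1=\Tr_{P_i}(1/x_i)+\phi_i^*$. The exponents $j$ of consecutive marks of a pair differ by $m$, apart from one gap of size less than $2m$. So the gaps between the marks in $S$ are less than $(w+1)m\le2y$. By Lemma \ref{lem:denominator} and the inequality $128\le2ry$, the function $x_i\Lambda_i\phi_i^*$ has degree at most
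\[
|S_i|+2ry+1<|S_i|+rd.
\]
The function $\psi_i=x_i\Tr_{P_i}(1/x_i)$ depends only on $s\bmod P_i$, so it has degree at most $rd$. Expanding the product over $i$, we obtain
\begin{equation}\label{eq:top}
\Pi_S=\prod_{\lambda\in S}\lambda\cdot\prod_{i=1}^k\psi_i+\big(\text{a function of degree less than }|S|+krd\big).
\end{equation}

We now sum over $U$, which has dimension $krd$. In $\Fbar$ we have
\[
\sum_{x\in A/P_i}x\Tr_{P_i}(1/x)=\sum_{j=0}^{rd-1}\ \sum_{x\ne0}x^{1-2^j}=1,
\]
since only $j=0$ contributes. Hence $\sum_{u\in U}\prod_i\psi_i(u)=1$. Let $\lambda_S$ be the product of the linear parts of the elements of $S$, restricted to $V'$. For fixed $u\in U$, the function $v\mapsto\prod_{\lambda\in S}\lambda(u+v)$ on $V'$ differs from $\lambda_S$ by a function of degree less than $|S|$. Also $\psi_i(u+v)=\psi_i(u)$. So \eqref{eq:top} and Lemma \ref{lem:degree}(2) give
\[
\sum_{u\in U}\Pi_S(u+v)=\lambda_S(v)+\big(\text{a function of degree less than }|S|\big).
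\]
By Lemma \ref{lem:degree}(3), these functions of $v$ are linearly independent as $S$ runs over the dense subsets. They all vanish outside the projection of $\mathcal{E}$ to $V'$. So this projection, and hence $\mathcal{E}$, has at least $\rho q^\sigma$ elements.
\end{proof}

\section{Sign patterns in progressions}\label{sec:prog}
\subsection{Auxiliary lemmas}
To apply Propositions \ref{prop:formula} and \ref{prop:poly}, we need the modulus $B$ in \eqref{eq:sketch} to factor in a typical way. The \emph{$y$-smooth part} of a non-zero polynomial is its largest monic divisor whose prime factors all have degree at most $y$. Large square factors are handled by differentiation, following Poonen \cite{Poo03}.

\begin{lem}\label{lem:sieve}
Let $D\ge1$ and $\epsilon>0$. There is $C_0=C_0(D,\epsilon)\ge2$ with the following property. Let $n\ge2$. Let $\Omega\in A[x]$ be separable, of degree between $1$ and $D$, with coefficients of degree at most $2Dn$. Assume that $\Omega$ has at most $D$ roots modulo every prime power. Let $y,e$ be integers with $y\ge C_0\log n$ and $C_0y\le e\le n$. Then for all but a proportion $\epsilon$ of $v\in A_e$:
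\begin{enumerate}
\item $\Omega(v)$ is not divisible by the square of a prime of degree greater than $y$,
\item the $y$-smooth part of $\Omega(v)$ has degree at most $C_0y$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $v=v_0^2+Tv_1^2$ uniformly at random. If $P^2\mid\Omega(v)$, then $P$ divides both $\Omega(v)$ and its derivative $\Omega_T(v)+v_1^2\Omega_x(v)$. So $P$ divides
\[
\Res_x\big(\Omega,\ \Omega_T+v_1^2\Omega_x\big),
\]
where both polynomials are given the formal degree $\deg_x\Omega$. This resultant has degree $O_D(n)$. Since $\Omega$ is separable, it vanishes for at most $D$ values of $v_1$. For any other $v_1$ there are $O_D(n)$ possible primes $P$. For each of them, the condition $P\mid\Omega(v)$ confines $v_0$ to at most $D$ classes modulo $P$. So the first property fails with probability $O_D(nq^{-y})$.

A prime power $P^j$ of degree at most $2y$ divides $\Omega(v)$ with probability at most $D|P|^{-j}$. Let $\Sigma$ be the sum of $\deg P$ over those of these prime powers that divide $\Omega(v)$. Since $\sum_{\deg P^j=i}\deg P=q^i$, the mean of $\Sigma$ is at most $2Dy$. So $\Sigma\le C_0y$, except with probability at most $2D/C_0$.

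The $y$-smooth part has degree at most $\Sigma$, unless $\Omega(v)$ is divisible by some $P^j$ with $j\ge2$ and $y<\deg P^j\le2y$. There are at most $2q^{i/2}$ such prime powers of degree $i$, so this has probability $O_D(q^{-y/2})$. The three probabilities sum to less than $\epsilon$ when $C_0$ is large.
\end{proof}

\begin{lem}\label{lem:params}
Let $E\ge k$ be an integer, let $C_0\ge2$, and let $C$ be large in terms of $E$ and $C_0$. Suppose that $n\ge1$ and $C\sqrt n\le h\le n$, and put $N=En$. Then there are integers $m\ge k$ and $w\ge1$ for which the quantities \eqref{eq:params} satisfy
\[
\max(64,\,C_0\log n)\le y=O(\Delta(n,h)),\qquad\sigma\le h/16,\qquad\rho\ge2^{-O(\Delta(n,h))}.
\]
The implied constants depend only on $E$ and $C_0$.
\end{lem}

\begin{proof}
Note that $n\ge C^2$ is large. If $h\le\sqrt n\log n$, then $\Delta(n,h)=\sqrt n$. We take $m=\lceil\sqrt n\rceil$ and $w=1$, and use $\sigma\le E\sqrt n+1$ and $\rho\ge2^{-\sigma}$. Otherwise $\Delta(n,h)=(n/h)\log n$. We take $m=\lceil32N/h\rceil$ and $w=\lceil C_0\log n\rceil$, so that $\sigma\le h/32+1$ and $\rho\ge1-N2^{-w}\ge1/2$.
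\end{proof}

\subsection{Proof of Theorem \ref{thm:patterns}}\label{sec:proofpatterns}
Implied constants depend only on $k$, and $C$ is chosen last.

We first reduce to the case where
\begin{equation}\label{eq:normal}
n+\deg M\text{ is odd},\qquad\partial\big((f_i+f_j)M\big)\ne0\quad\text{for }i\ne j.
\end{equation}
For each pair $i\ne j$, there is at most one prime $G$ for which $(f_i+f_j)MG$ is a square. Choose a prime $G$ of degree $O(1)$ other than these, with $|G|>k$ and $n+\deg(MG)$ odd. Since $|G|>k$ and $(f_i,M)=1$, there is $a\in A_{\deg G}$ such that $G$ divides none of the $f_i+Ma$. Replace $M$, $f_i$ and $h$ by $MG$, $f_i+Ma$ and $h-\deg G$. This preserves coprimality and admissibility, and affects the statement only through the value of $C$. So we assume \eqref{eq:normal}.

Take $C_0$ from Lemma \ref{lem:sieve} with $D=1$ and $\epsilon=1/(4k)$. Take $y,\sigma,\rho$ from Lemma \ref{lem:params} with $E=k$, and let $d=2y+2$. Since $y=O(\sqrt n)$, every quantity below that is $O(y)$ may be assumed to be at most $h/100$. Put
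\[
B_i(g)=\partial\big((f_i+Mg)M\big)=\partial(f_iM)+M\,\partial g.
\]
For $g\in A_h$ this is a monic polynomial of degree less than $n$. By \eqref{eq:normal}, the sums $B_i(g)+B_j(g)$ with $i\ne j$ are non-zero and independent of $g$.

There are at least $q^d/(2d)$ primes of degree $d$, and $q^d\ge n^2$. So we can choose distinct primes $P_1,\ldots,P_k$ of degree $d$ that divide neither $M$ nor any of these sums. Let $L_0$ be the product of the primes with $|P|\le16k$, and let $L=L_0P_1^2\cdots P_k^2$. Then $\deg L=O(y)$. By admissibility there is $g_0\in A_{2\deg L}$ such that every $g\equiv g_0\bmod L^2$ satisfies, for all $i$,
\begin{equation}\label{eq:forced}
P^2\nmid f_i+Mg\quad\text{for }P\mid L_0,\qquad\frac{f_i+Mg}{M}\equiv P_i^2+P_i^3\bmod P_i^4.
\end{equation}
Differentiating the congruence and using \eqref{eq:partial} gives $v_{P_i}(B_i(g))=1$. By the choice of $P_i$, it follows that $P_i\nmid B_j(g)$ for $j\ne i$.

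Let $g=g_0+L^2v$, with $v$ uniformly random in $A_{h-2\deg L}$. Then $\partial v$ is uniform in $A_e$, where $e=\lfloor h/2\rfloor-\deg L$. We have
\[
B_i(g)=\Gamma_i\,\Omega_i(\partial v),\qquad\Gamma_i=\gcd(B_i(g_0),ML),\qquad\Omega_i(x)=\frac{B_i(g_0)+MLx}{\Gamma_i}.
\]
The two coefficients of $\Omega_i$ are coprime and have degree at most $n$, so Lemma \ref{lem:sieve} applies to $\Omega_i$. The probability that $P^2\mid f_i+Mg$ for some $i$ and some $P$ of degree at most $y$ is at most
\[
k\sum_{|P|>16k}|P|^{-2}\le\frac18.
\]
So for at least half of our $g$ this does not happen, and both conclusions of Lemma \ref{lem:sieve} hold for all $i$. Call these $g$ \emph{typical}. There are $q^{h-O(y)}$ of them.

Fix a typical $g$. Let $Q$ be $L_0$ times the product of the $y$-smooth parts of the $\Omega_i(\partial v)$. Then $\deg Q=O(y)$, and all prime factors of $Q$ have degree at most $y$. We have
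\[
v_P(B_i(g))\le\begin{cases}v_P(MQ)&\text{if }\deg P\le y,\\ v_P(M)+1&\text{if }\deg P>y.\end{cases}
\]
Write $B_i(g)=B_{i,1}B_{i,2}$, where $B_{i,1}$ collects the primes that divide $MQ$. Then $B_{i,1}$ divides $(MQ)^2$. The factor $B_{i,2}$ is squarefree, and its prime factors have degree greater than $y$. A common prime factor $P$ of $B_{i,1}$ and $f_i+Mg$ would not divide $M$. It would thus have degree at most $y$, and $P^2$ would divide $f_i+Mg$ by \eqref{eq:partial}. This is excluded for typical $g$.

Let $V=QA_{kd+\sigma}$. Its elements have degree less than $\sigma+O(y)\le h/8$. So for each $i$, Proposition \ref{prop:formula} applies to $f_i+Mg$. By \eqref{eq:forced}, it expresses $\mu(f_i+M(g+s^8))$ through a function $\phi_i$ of the form required in Proposition \ref{prop:poly}, with $\mathcal{P}_i$ the set of primes dividing $B_{i,2}/P_i$. The degrees of these primes sum to at most $kn=N$. Hence there are at least $\rho q^\sigma$ elements $s\in V$ with
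\[
\mu\big(f_i+M(g+s^8)\big)=\varepsilon_i\quad\text{for all }i.
\]

We have found at least $\rho q^{h+\sigma-O(y)}$ pairs $(g,s)$, and in each of them $g+s^8\in A_h$. Since $\deg s\le\sigma+O(y)$, a given value of $g+s^8$ comes from at most $q^{\sigma+O(y)}$ pairs. So there are at least $\rho q^{h-O(y)}\ge q^{h-O(\Delta(n,h))}$ distinct values. \qed

\subsection{Proof of Theorem \ref{thm:coeff} and Corollary \ref{cor:linnik}}
A single polynomial $f_1+Mx$ with $(f_1,M)=1$ is always admissible. Let $C_1$ be the constant of Theorem \ref{thm:patterns} for $k=1$. If $h\ge C_1\sqrt n$, then $q^{h-C_1\Delta(n,h)}\ge1$. Theorem \ref{thm:coeff} is the case $M=1$, $h=n-\ell$.

For the corollary, we may assume that $M$ is monic. Take $f_1\in\mathcal{M}_{n,q}$ congruent to $a$ modulo $M$, and $h=n-\deg M$. If $h\ge(C_1^2+1)\sqrt{\deg M}$, then
\[
h^2\ge C_1^2h+h\sqrt{\deg M}\ge C_1^2(h+\deg M)=C_1^2n,
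\]
so Theorem \ref{thm:patterns} applies. \qed

\section{Values of polynomials}\label{sec:values}
In this section $q$ and the $F_i$ are fixed, implied constants may depend on them, and $n$ is large.

\subsection{Good and bad primes}
Let $F=F_1\cdots F_k$ have degree $D$ in $x$. Let $\theta_1,\ldots,\theta_D$ be its roots, which are distinct, and let $K'$ be its splitting field. Since $K'/K$ is separable, a product of two distinct primes is not a square in $K'$. So for $j\ne j'$, at most one prime $G$ makes $G(\theta_j+\theta_{j'})$ a square. We may therefore choose a prime $G$, with $|G|>D$ and $n+\deg G$ odd, such that the elements
\[
\vartheta_j=\partial(G\theta_j)
\]
are distinct. One choice of $G$ suffices for each parity of $n$, and we regard $G$ as fixed. For $z\in A$ put
\[
\Theta_i(x)=\prod_{j:\,F_i(\theta_j)=0}(x+\vartheta_j)\in K[x],\qquad B_i(z)=\Theta_i(\partial(Gz)).
\]
Call a prime $P$ \emph{good} if $|P|>16D$, the $\Theta_i$ are integral at $P$, and the following are units at $P$: the prime $G$, the leading coefficient of $F$, and the discriminants of $F$ and of $\prod_i\Theta_i$. The other primes are \emph{bad}, and there are finitely many of them.

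Let $P$ be good, and embed $K'$ in $\Fbar((T-\beta_P))$. The $\theta_j$ are power series with distinct constant terms, and so are the $\vartheta_j$. By \eqref{eq:partial},
\begin{equation}\label{eq:branch}
\Big(\frac{z+\theta_j}{G}\Big)'=\frac{(\partial(Gz)+\vartheta_j)^2}{G^2}.
\end{equation}
At most one of these $D$ series vanishes at $\beta_P$, so $P$ divides at most one $B_i(z)$. If $P$ divides $B_i(z)$, then the vanishing series belongs to a root $\theta_j$ of $F_i$, and it vanishes to order $2v_P(B_i(z))$. Being unique, this $\theta_j$ has coefficients in $A/P$.

\subsection{Formula for \texorpdfstring{$\mu$}{mu} on polynomial values}
The next statement replaces Proposition \ref{prop:formula}. Expressing such a discriminant as a product over the points of a plane intersection goes back to Conrad, Conrad and Gross \cite{CCG08}.

\begin{proposition}\label{prop:values}
There is a constant $e_0\ge1$ with the following property. Fix $i$. Let $z\in\mathcal{M}_{n,q}$, let $Q$ be monic, and let $\mathcal{P}$ be the set of good primes that divide $B_i(z)$ but not $Q$. Assume that
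\begin{enumerate}
\item $v_P(Q)\ge\max(v_P(B_i(z)),0)+e_0$ for all bad $P$,
\item $v_P(Q)\ge v_P(B_i(z))$ for good $P\mid Q$, and $v_P(B_i(z))=1$ for $P\in\mathcal{P}$,
\item $G\nmid F_i(z)$, and $P^2\nmid F_i(z)$ for all $P\mid Q$.
\end{enumerate}
Then there are $\kappa\in\FF_2$ and $a_P,c_P\in A/P$ for $P\in\mathcal{P}$ such that
\[
\mu\big(F_i(z+Gs^8)\big)=(-1)^{\phi(s)},\qquad\phi(s)=\kappa+\sum_{P\in\mathcal{P}}\Tr_P\Big(\frac{c_P}{s+a_P}\Big),
\]
whenever $s\in QA$, $\deg s\le n/12$ and $s\not\equiv a_P\bmod P$ for all $P\in\mathcal{P}$. If $P\in\mathcal{P}$ and $(z+\theta)/G\equiv P^2+P^3\bmod P^4$ for a root $\theta$ of $F_i$, then $a_P=0$ and $c_P=1$.
\end{proposition}

\begin{proof}
Let $D_i=\deg_xF_i$. Lift $z$, $G$ and the coefficients of $F_i$, and put
\[
H(T,Z)=\wt F_i(\wt z+\wt GZ)\in\OO[T,Z].
\]
Let $\wt Q=\prod_P\wt P^{v_P(Q)}$. For $s=Qs_1$ we use the lift $\wt s=\wt Q\wt s_1$.

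Since $n$ is large, $H(T,0)$ has a unit leading coefficient. If $n_0$ is its degree, then
\begin{equation}\label{eq:coeffs}
\text{the coefficient of $Z^j$ in $H$ has degree at most }n_0-j(n-\deg G).
\end{equation}
So $H(T,\wt s^{\,8})$ is a lift of $F_i(z+Gs^8)$ whose leading term does not depend on $s$.

Let $P\in\mathcal{P}$. By Hensel's lemma, over an unramified extension of $\OO_P$ we can write $H$ as a unit times $\prod_j(Z+\Phi_j)$, where $\Phi_j$ is a power series in $\tau$ that reduces to $(z+\theta_j)/G$. By \eqref{eq:branch}, all the $\Phi_j'$ are units except for one. The exceptional series $\Phi$ lies in $\OO_P[[\tau]]$, and $\bar\Phi'$ vanishes to order exactly $2$. We define $a_P$ and $c_P$ by applying Lemma \ref{lem:local} to $\Phi$. This gives the last claim.

Let $s$ be as in the statement. We check that $F_i(z+Gs^8)$ is squarefree. For $P\mid Q$, it is congruent to $F_i(z)$ modulo $P^2$. Any other $P$ is good, and $P^2$ divides the value only if $(z+\theta_j)/G+s^8$ has a multiple zero at $\beta_P$ for some root $\theta_j$ of $F_i$. That forces $P\in\mathcal{P}$ and $s\equiv a_P\bmod P$.

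The derivative of $H(T,\wt s^{\,8})$ is congruent to $H_T(T,\wt s^{\,8})$ modulo $8$. So, modulo $8$ and up to a unit independent of $s$, the discriminant of its monic associate is the unit
\[
\mathcal{R}(s)=\prod_\alpha H_T(\alpha,\wt s(\alpha)^8),
\]
where $\alpha$ runs over the roots of $H(T,\wt s^{\,8})$. Let $s_0$ be another polynomial satisfying the conditions on $s$. By Lemmas \ref{lem:swan} and \ref{lem:local}, it suffices to prove that
\begin{equation}\label{eq:goal}
\frac{\mathcal{R}(s)}{\mathcal{R}(s_0)}\equiv\prod_{P\in\mathcal{P}}\frac{\mathcal{N}_P(\wt s)}{\mathcal{N}_P(\wt s_0)}\pmod8.
\end{equation}

Let $W=\Res_Z(H,H_T)$, where both polynomials are given the formal degree $D_i$. With $x=\wt z+\wt GZ$ and $Y=\wt G\wt z'-\wt G'\wt z$, we have
\[
\wt GH_T=\wt G\,(\wt F_i)_T+(Y+\wt G'x)(\wt F_i)_x.
\]
So $W$ is a polynomial of degree at most $D_i$ in $Y$, with fixed coefficients in $\OO[T]$. Modulo $2$, the value of the right side at a root $x=\theta_j$ of $F_i$ is $(F_i)_x(\theta_j)\,(\partial(Gz)+\vartheta_j)^2$. Hence
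\begin{equation}\label{eq:resultant}
\bar W=R_i\,B_i(z)^2,
\end{equation}
where $R_i\ne0$ is a fixed product of powers of $G$, the leading coefficient of $F_i$ and the discriminant of $F_i$. Its prime factors are bad. Choosing $e_0$ large, we obtain $v_P(\bar W)\le2v_P(Q)$ for all $P\mid Q$. Since $n+\deg G$ is odd, $(Gz)'$ has degree $n+\deg G-1$. So $\deg W-\deg\bar W=O(1)$.

Consider the curve $H=0$ over $\overline{\QQ}_2$. The coefficients of $\bar H$ are coprime, because $F_i$ is irreducible and $G\nmid F_i(z)$. The roots of $H(T,0)$ are integral, so the curve has no component on which $T$ is constant. It is reduced because $F_i$ is separable, and $H_T$ vanishes on no component because $W\ne0$. On the smooth projective models of its components, let
\[
\varphi=\frac{Z-\wt s^{\,8}}{Z-\wt s_0^{\,8}}.
\]
This function equals $1$ at every pole of $T$, by \eqref{eq:coeffs}, and also at every other pole of $Z$. Its divisor is the sum of the points $(\alpha,\wt s(\alpha)^8)$ minus the corresponding sum for $s_0$. Indeed, the roots $\alpha$ are simple, so these are transversal intersections at smooth points. The function $H_T$ is finite and non-zero at all of them.

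Weil reciprocity \cite[Ch.~III]{Ser88} states that $H_T(\operatorname{div}\varphi)=\varphi(\operatorname{div}H_T)$ when the two divisors are disjoint. It gives
\[
\frac{\mathcal{R}(s)}{\mathcal{R}(s_0)}=\prod\varphi(T_0,Z_0),
\]
where the product runs, with multiplicity, over the zeros of $H_T$ with finite coordinates $(T_0,Z_0)$. Each $T_0$ is a root of $W$. Write $|\cdot|_2$ for the $2$-adic absolute value. By \eqref{eq:resultant} there are three cases.
\begin{enumerate}
\item $|T_0|_2>1$. Since $\deg W-\deg\bar W=O(1)$, the Newton polygon of $W$ shows that $|T_0|_2\ge2^c$ for a constant $c>0$. By \eqref{eq:coeffs}, $|Z_0|_2\ge|T_0|_2^{n-\deg G}$. On the other hand $|\wt s(T_0)^8|_2\le|T_0|_2^{2n/3}$, and likewise for $s_0$. So $\varphi(T_0,Z_0)\equiv1\bmod8$ for large $n$.
\item $T_0$ reduces to a root of a prime $P\mid Q$. The Newton polygon of $W$ at a lift of that root shows that $\wt P(T_0)$ has valuation at least $1/v_P(\bar W)$. So $\wt Q(T_0)$ has valuation at least $1/2$, and $\wt s(T_0)^8\equiv\wt s_0(T_0)^8\equiv0\bmod8$. If $|Z_0|_2<1$, then $F_i(z)$ and its derivative would vanish at a root of $P$, against the third assumption. So $|Z_0|_2\ge1$, and again $\varphi(T_0,Z_0)\equiv1\bmod8$.
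\item $T_0$ reduces to a root of a prime $P\in\mathcal{P}$. On the branch $Z=-\Phi_j$, the function $H_T$ is a unit times $\Phi_j'$. So the zeros over $\beta_P$ are the two zeros of $\Phi'$ on the branch $Z=-\Phi$, and the zeros over the other roots of $P$ are their conjugates. Together they contribute $\mathcal{N}_P(\wt s)/\mathcal{N}_P(\wt s_0)$.
\end{enumerate}
This proves \eqref{eq:goal}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:values}}
Take $C_0$ from Lemma \ref{lem:sieve} with $\epsilon=1/(4k)$, and take $y,\sigma,\rho$ from Lemma \ref{lem:params} with $E=D$. As before, quantities that are $O(y)$ may be assumed to be at most $h/100$.

By admissibility and $|G|>D$, there is a fixed $z_0\in A$ such that $G\nmid F(z_0)$, and $P^2\nmid F_i(z_0)$ for all $i$ and all bad $P$. The map $z\mapsto\partial(Gz)$ takes infinitely many values on any residue class, so we may also assume that all $B_i(z_0)$ are non-zero. Let $L_0$ be a fixed high power of the product of the bad primes. Then for $z\equiv z_0\bmod GL_0^2$ and bad $P$, the polynomial $\Theta_i(\partial(Gz)+GL_0x)$ has constant term of valuation $v_P(B_i(z_0))$, and its other coefficients have larger valuation.

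Let $d$ be the least multiple of $[K':K]$ with $d\ge2y+2$. By the prime number theorem for $K'$ \cite[Thm.~5.12]{Ros02}, there are $\gg q^d/d$ primes of $K'$ with residue field $\FF_{q^d}$. All but $O(q^{d/2})$ of them lie over completely split primes of degree $d$. So we can choose distinct good primes $P_1,\ldots,P_k$ of degree $d$ that split completely in $K'$. For each $i$, fix a root $\theta^{(i)}$ of $F_i$ in the completion of $A$ at $P_i$.

Put $L=L_0P_1^2\cdots P_k^2$. Since $\deg L=O(y)$, there is $z_1\in f+A_h$ with
\[
z_1\equiv z_0\bmod GL_0^2,\qquad\frac{z_1+\theta^{(i)}}{G}\equiv P_i^2+P_i^3\bmod P_i^4\quad\text{for all }i.
\]
Let $z=z_1+GL^2v$, with $v$ uniformly random in $A_{h-\deg(GL^2)}$. Then $z$ satisfies the same congruences. By \eqref{eq:branch}, $v_{P_i}(B_i(z))=1$ and $P_i\nmid B_j(z)$ for $j\ne i$. We have $B_i(z)=\Gamma_i\,\Omega_i(\partial v)$, where
\[
\Gamma_i=P_i\prod_{P\text{ bad}}P^{v_P(B_i(z_0))},\qquad\Omega_i(x)=\frac{\Theta_i(\partial(Gz_1)+GLx)}{\Gamma_i}\in A[x].
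\]
Modulo a prime dividing $L$, the polynomial $\Omega_i$ is a non-zero constant. Modulo any other prime it is separable of degree $D_i$. So it has at most $D$ roots modulo every prime power. Its coefficients have degree at most $2Dn$, and Lemma \ref{lem:sieve} applies.

The probability that $P^2\mid F_i(z)$ for some $i$ and some good $P$ of degree at most $y$ is at most $D\sum_{|P|>16D}|P|^{-2}\le1/8$. So there are $q^{h-O(y)}$ values of $z$ for which this does not happen and the conclusions of Lemma \ref{lem:sieve} hold for all $i$.

Fix such a $z$. Let $Q$ be the product of the $y$-smooth parts of the $\Omega_i(\partial v)$ and a large fixed power of $L_0$. Then $\deg Q=O(y)$, and the assumptions of Proposition \ref{prop:values} hold for every $i$. The set $\mathcal{P}$ for the index $i$ consists of $P_i$ and a set $\mathcal{P}_i$ of primes of degree greater than $y$ that do not divide $QP_1\cdots P_k$. The degrees of the primes in all the $\mathcal{P}_i$ sum to at most $Dn/2+O(1)\le N$.

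The elements of $V=QA_{kd+\sigma}$ have degree less than $\sigma+O(y)\le h/12$. By Propositions \ref{prop:values} and \ref{prop:poly}, at least $\rho q^\sigma$ elements $s\in V$ satisfy
\[
\mu\big(F_i(z+Gs^8)\big)=\varepsilon_i\quad\text{for all }i.
\]
Each $z+Gs^8$ lies in $f+A_h$, and comes from at most $q^{\sigma+O(y)}$ pairs $(z,s)$. As in \S\ref{sec:proofpatterns}, we obtain at least $q^{h-O(\Delta(n,h))}$ distinct values. \qed

\begin{thebibliography}{CFMRS00}

\bibitem[BK12]{BK12} E.~Ben-Sasson and S.~Kopparty. Affine dispersers from subspace polynomials. \emph{SIAM J. Comput.}, 41:880--914, 2012.

\bibitem[Car52]{Car52} L.~Carlitz. A theorem of Dickson on irreducible polynomials. \emph{Proc. Amer. Math. Soc.}, 3:693--700, 1952.

\bibitem[Car15]{Car15} D.~Carmon. The autocorrelation of the M\"obius function and Chowla's conjecture for the rational function field in characteristic 2. \emph{Philos. Trans. Roy. Soc. A}, 373:20140311, 2015.

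\bibitem[CCG08]{CCG08} B.~Conrad, K.~Conrad, and R.~Gross. Prime specialization in genus 0. \emph{Trans. Amer. Math. Soc.}, 360:2867--2908, 2008.

\bibitem[CFMRS00]{CFMRS00} J.~Cassaigne, S.~Ferenczi, C.~Mauduit, J.~Rivat, and A.~S\'ark\"ozy. On finite pseudorandom binary sequences. IV. The Liouville function. II. \emph{Acta Arith.}, 95:343--359, 2000.

\bibitem[FG13]{FG13} X.~Feng and G.~Gong. On algebraic immunity of trace inverse functions over finite fields with characteristic two. Cryptology ePrint Archive, Paper 2013/585.

\bibitem[FR26]{FR26} K.~Ford and M.~Radziwi\l\l. Sign changes of the Liouville function in arithmetic progressions. arXiv:2605.03349, 2026.

\bibitem[Gor19]{Gor19} O.~Gorodetsky. Irreducible polynomials over $\FF_{2^r}$ with three prescribed coefficients. \emph{Finite Fields Appl.}, 56:150--187, 2019.

\bibitem[Gor20]{Gor20} O.~Gorodetsky. Mean values of arithmetic functions in short intervals and in arithmetic progressions in the large-degree limit. \emph{Mathematika}, 66:373--394, 2020.

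\bibitem[Hay65]{Hay65} D.~R.~Hayes. The distribution of irreducibles in $\mathrm{GF}[q,x]$. \emph{Trans. Amer. Math. Soc.}, 117:101--127, 1965.

\bibitem[KR16]{KR16} J.~P.~Keating and Z.~Rudnick. Squarefree polynomials and M\"obius values in short intervals and arithmetic progressions. \emph{Algebra Number Theory}, 10:375--420, 2016.

\bibitem[MR16]{MR16} K.~Matom\"aki and M.~Radziwi\l\l. Multiplicative functions in short intervals. \emph{Ann. of Math.}, 183:1015--1056, 2016.

\bibitem[MT26]{MT26} K.~Matom\"aki and J.~Ter\"av\"ainen. Linnik's problem for multiplicative functions. arXiv:2605.27833, 2026.

\bibitem[NGG06]{NGG06} Y.~Nawaz, G.~Gong, and K.~C.~Gupta. Upper bounds on algebraic immunity of Boolean power functions. In \emph{Fast Software Encryption}, Lecture Notes in Comput. Sci. 4047, pages 375--389. Springer, 2006.

\bibitem[Poo03]{Poo03} B.~Poonen. Squarefree values of multivariable polynomials. \emph{Duke Math. J.}, 118:353--373, 2003.

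\bibitem[Ros02]{Ros02} M.~Rosen. \emph{Number Theory in Function Fields}. Springer, 2002.

\bibitem[Saw21]{Saw21} W.~Sawin. Square-root cancellation for sums of factorization functions over short intervals in function fields. \emph{Duke Math. J.}, 170:997--1026, 2021.

\bibitem[Saw24]{Saw24} W.~Sawin. Square-root cancellation for sums of factorization functions over squarefree progressions in $\FF_q[t]$. \emph{Acta Math.}, 233, 2024.

\bibitem[Ser88]{Ser88} J.-P.~Serre. \emph{Algebraic Groups and Class Fields}. Springer, 1988.

\bibitem[Smo87]{Smo87} R.~Smolensky. Algebraic methods in the theory of lower bounds for Boolean circuit complexity. In \emph{Proc. 19th ACM Symposium on Theory of Computing}, pages 77--82, 1987.

\bibitem[SS22a]{SS22a} W.~Sawin and M.~Shusterman. On the Chowla and twin primes conjectures over $\FF_q[T]$. \emph{Ann. of Math.}, 196:457--506, 2022. Theorem numbers refer to arXiv:1808.04001.

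\bibitem[SS22b]{SS22b} W.~Sawin and M.~Shusterman. M\"obius cancellation on polynomial sequences and the quadratic Bateman--Horn conjecture over function fields. \emph{Invent. Math.}, 229:751--927, 2022.

\bibitem[Swa62]{Swa62} R.~G.~Swan. Factorization of polynomials over finite fields. \emph{Pacific J. Math.}, 12:1099--1106, 1962.

\end{thebibliography}
\end{document}
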